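\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\IR}{\mathbb R}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\IC}{\mathbb C}
\newcommand{\IH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}

\title{The $r$-generator arithmetic hyperbolic lattices; \\ $r\geq 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, up to conjugacy, only finitely many arithmetic lattices of hyperbolic $3$-space are generated by two elements, whatever their orders. For $r$ generators we show that the invariant trace field has degree less than $350\log r+42000$, and that the order $\log r$ is best possible. We also verify, for hyperbolic manifolds, a conjecture of M. Gromov relating free subgroups to the systole.
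\end{abstract}

\section{Introduction}

Dehn surgery on two-bridge links produces infinitely many two-generator lattices in $\PSL(2,\IC)$, and very few of them are arithmetic. Maclachlan and Martin \cite{MM} showed that only finitely many arithmetic lattices are generated by two elements of finite orders $p$ and $q$. The main theorem of their paper \cite{MM6} is that there are $16$ with $p,q\geq 6$, all having $p=q\in\{6,8,10,12\}$. They single out the lack of effective bounds on the degree of the field as the chief obstacle to going further.

In this paper we remove the hypothesis on the orders from the finiteness theorem, so that either generator may be elliptic, parabolic or loxodromic. We also give an effective bound on the degree, and on the torsion, for any number of generators.

\medskip

We recall what is known. The arithmetic lattices generated by a parabolic element and a parabolic or elliptic element are listed in \cite{GMM,CMMO}. Martin, Salehi and Yamashita \cite{MSY} list those with two elliptic generators, one of order $4$, and they record the finiteness of all two-generator arithmetic lattices as expected but unknown. An earlier preprint of Belolipetsky \cite{Bel} states the co-compact case, with a sketch of a proof by other methods; we do not use it.

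For closed arithmetic $3$-manifolds, Biringer and Souto \cite{BS}, following ideas of Agol, showed that an upper bound on the rank and a lower bound on the injectivity radius leave finitely many commensurability classes. Zevenbergen \cite{Zev} has recently removed the condition on the injectivity radius. The torsion-free co-compact cases of parts 2 and 3 of our theorem are therefore known. Groups with torsion do not reduce to that case directly, since the index of a torsion-free subgroup is not controlled until the degree is.

\medskip

The proof compares two estimates for the number of elements of a group which move a point by at most a given distance. The first comes from norms and discriminants, in the manner of \cite{MM,MM6}. It says that when the degree is $N$, this number is polynomial in $N$ for distances up to a fixed multiple of $N$. The second is geometric, and is the principal new ingredient. It says that a group with few generators, in which this number is always small, is virtually free. Together they bound the degree. The traces are then confined to a discrete set, and combination arguments complete the proof.

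Our main result is the following. Here $k\G$ is the invariant trace field, $\phi$ is Euler's function and logarithms are natural.

\begin{theorem}\label{main}
Fix $r\geq2$. Let $\G$ be an arithmetic Kleinian group generated by $r$ elements, of finite or infinite order.
\begin{enumerate}
\item We have
\[ [k\G:\IQ]<350\log r+42000, \]
and $\phi(p)$ satisfies the same bound whenever $\G$ has an element of finite order $p$. No bound for the degree which is $o(\log r)$ is possible.
\item If $r=2$, then $\G$ lies in one of finitely many conjugacy classes.
\item $\G$ lies in one of finitely many commensurability classes.
\item If $\G$ is co-compact and the generators have finite orders $p_1,\dots,p_r\geq3$, then $\G$ lies in one of finitely many conjugacy classes.
\end{enumerate}
The finite lists depend only on $r$.
\end{theorem}

The conjecture of Hilden, Lozano and Montesinos settled in \cite{MM6} concerns two-bridge links. The group of a $b$-bridge link is generated by $b$ meridians, so we obtain a counterpart for every bridge number.

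\begin{corollary}
For each $b\geq2$ there are only finitely many compact arithmetic hyperbolic orbifolds with underlying space the $3$-sphere, singular set a knot or link of bridge number at most $b$, and all cone orders at least $3$. Each cone order $p$ satisfies $\phi(p)<350\log b+42000$.
\end{corollary}

The geometric estimate holds in all dimensions and uses no arithmetic. We write $\rho$ for hyperbolic distance.

\begin{theorem}\label{geom}
Let $\G$ be a discrete group of isometries of $\IH^n$ generated by $r\geq 2$ elements, and let $m\geq1$ be an integer. Suppose that for every $x\in\IH^n$
\[ \#\{g\in\G:\rho(x,gx)\leq 4\log(264\,rm)\}\leq m. \]
Then $\G$ has totally disconnected limit set, and it is convex co-compact and virtually free.
\end{theorem}

A torsion-free virtually free group is free, so the case $m=1$ gives the next corollary.

\begin{corollary}\label{gromov}
If the shortest closed geodesic of a closed hyperbolic manifold $M$ has length $s$, then every subgroup of $\pi_1(M)$ generated by fewer than $e^{s/4}/264$ elements is free.
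\end{corollary}

Gromov \cite[\S2.4]{Gr} obtained a bound of order $s/\log s$, which is also the order given by Avramidi and Delzant \cite{AD}. He conjectured that the true bound is exponential, and noted that this was open even for hyperbolic $3$-manifolds. Certain congruence towers were treated in \cite{Bel2}.

\medskip

\noindent{\bf Notes:} Part 2 of Theorem \ref{main} fails for $r=3$, as the cyclic covers of the figure eight knot complement show. In part 4, co-compactness is automatic if some $p_i\notin\{3,4,6\}$. Unlike \cite{MM6}, we do not enumerate the groups. Our constants are too large for a search, and the proofs of parts 2--4 give no count. No machine computation is used.

\section{Arithmetic Lattices}

\subsection{Parameters}

We refer to \cite{MR} for the general theory. Let $\G$ be an arithmetic Kleinian group, $k=k\G$ and $N=[k:\IQ]$. The field $k$ has exactly one complex place, all traces are algebraic integers, and the invariant quaternion algebra $A\G$ ramifies at every real place. If $\G$ has a parabolic element then $N=2$. For $f,g\in\G$ put
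\[ \beta(f)=\tr^2 f-4,\qquad \gamma(f,g)=\tr[f,g]-2=-\det(fg-gf). \]
If $f$ is diagonal and $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, then $\gamma(f,g)=-bc\,\beta(f)$.

By the Skolem--Noether theorem each element of $\G$ is a scalar multiple of an element of $A\G$. Hence these parameters are integers of $k$, and a real embedding $\tau$ of $k$ takes them to the parameters of a pair in ${\rm SU}(2)$. There $-bc=|b|^2\in[0,1]$, and so
\begin{equation}\label{real}
-4\leq\tau(\beta(f))\leq\tau(\gamma(f,g))\leq0.
\end{equation}

\begin{lemma}\label{basic}
\begin{enumerate}
\item A bounded subset of $\IC$ contains only finitely many parameters $\beta(f)$, $\gamma(f,g)$ of arithmetic Kleinian groups of degree at most a given number.
\item If $f\in\G$ has finite order $p$, then $\phi(p)\leq N$ and $p\leq\max\{6,N^2\}$.
\item If $f\in\G$ is loxodromic, its translation length $\ell$ is at least $1/(40N^2)$.
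\end{enumerate}
\end{lemma}

\pf By (\ref{real}), the numbers in 1 are algebraic integers of bounded degree with bounded conjugates.

For 2, the real field $\IQ(\cos2\pi/p)$ is a proper subfield of $k$, and $\phi(p)\geq\sqrt p$ when $p>6$.

For 3, the multiplier $\mu$ of $f$ satisfies $\mu+\mu^{-1}=\beta(f)+2$. It is a unit of degree $n$ with $2\leq n\leq2N$, and its conjugates have modulus $1$ or $e^{\pm\ell}$. Dobrowolski \cite{Dob} proved that a non-zero algebraic integer of degree $n$, other than a root of unity, has a conjugate of modulus at least $1+(\log n)/(6n^2)$. Thus $e^\ell\geq1+(\log2)/(24N^2)$, which gives 3. \eop

\subsection{Norm method}

The next result is an explicit counting form, for $\PSL(2,\IC)$, of the arithmetic Margulis lemma of Fraczyk, Hurtado and Raimbault \cite{FHR}. That lemma has been applied to surface bundles in \cite{CLM}.

\begin{theorem}\label{count}
Suppose $N>34$ and put $T=(N-34)/78$. For each $x\in\IH^3$ the set $\Sigma=\{g\in\G:\rho(x,gx)\leq T\}$ has at most $N^{12}$ elements.
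\end{theorem}

\pf Suppose first that $f=g_1^{-1}g_2$ is loxodromic for some $g_1,g_2\in\Sigma$. We claim that every $g\in\Sigma$ preserves the axis of $f$. If $g$ does not, put
\[ Q_j=\gamma(f^j,g)\big(\gamma(f^j,g)-\beta(f^j)\big),\qquad Q=\prod_{j=1}^{16}Q_j^{\,17-j}. \]
With $f$ diagonal we have $Q_j=abcd\,\beta(f^j)^2$. By discreteness $f$ and $gfg^{-1}$ have no common fixed point, so $Q$ is a non-zero integer of $k$. The weights $17-j$ sum to $136$, and the mean of $j$ with these weights is $6$.

At a real place, (\ref{real}) gives $|\tau(Q_j)|\leq\tau(\beta(f^j))^2/4$. Also $|\tau(\beta(f^j))|=|z^j-1|^2$, where $|z|=1$ and $z$ does not depend on $j$. Hadamard's inequality for the Vandermonde determinant of $1,z,\dots,z^{16}$ gives $\prod_j|z^j-1|^{2(17-j)}\leq17^{17}$. Hence
\[ |\tau(Q)|^{1/136}\leq 17^{1/4}/4<e^{-2/3}. \]

At the complex place, conjugate so that ${\rm SU}(2)$ fixes $x$. The operator norm then satisfies $\|h\|^2=e^{\rho(x,hx)}$. Thus $|\gamma(f,g)|\leq\|fg-gf\|^2\leq4e^{3T}$ and $|\beta(f)|\leq4e^{2T}$, so that $|Q_1|\leq32e^{6T}$. If $\lambda^{\pm1}$ are the eigenvalues of $f$, then
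\[ |\beta(f^j)/\beta(f)|=|\lambda^{j-1}+\lambda^{j-3}+\dots+\lambda^{1-j}|^2\leq j^2e^{2(j-1)T}. \]
So $|Q_j|\leq32j^4e^{(4j+2)T}$, and the AM/GM inequality yields
\[ |Q|^{1/136}\leq32\cdot6^4\,e^{26T}<e^{10.64+26T}. \]
The norm of $Q$ has modulus at least $1$, whence $\frac23(N-2)<21.28+52T$. This says $N<34+78T$, a contradiction, and the claim follows.

Let $p$ be the order of the pointwise stabiliser of the axis, and let $\ell$ be the least positive translation length along it. Elements of $\Sigma$ move the projection of $x$ to the axis by at most $T$. Counting separately those which preserve and reverse its direction, Lemma \ref{basic} gives
\[ |\Sigma|\leq2p(2T/\ell+1)\leq2N^2(80TN^2+1)\leq N^{12}. \]

In the remaining case $g^{-1}h$ is elliptic for all distinct $g,h\in\Sigma$. Here we use the standard polynomial argument for sets with few distances. Elements of order $p$ have $\phi(p)$ possible traces, both signs included. By Lemma \ref{basic}, the elliptic traces $t_1,\dots,t_s$ of $\G$ therefore number $s<N^3$. Lift the elements of $\Sigma$ to $\SL(2,\IC)$ and put
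\[ P_g(X)=\prod_{i=1}^s\big(\tr(g^{-1}X)-t_i\big), \]
a polynomial of degree $s$ in the four entries of $X$. For $g,h\in\Sigma$ we have $P_g(h)\neq0$ exactly when $g=h$. So the $P_g$ are linearly independent, and $|\Sigma|\leq(s+1)^4\leq N^{12}$. \eop

\section{Virtually Free Groups}

In this section we prove Theorem \ref{geom}. Put
\[ \eps=\frac1{264\,rm},\qquad R=2\log\frac1\eps. \]
Thus $e^{-R}=\eps^2$, and at most $m$ elements of $\G$ move any given point by $2R$ or less. Balls $B(x,t)$ are closed. For $x,a,b\in\IH^n$ define
\[ \sigma_x(a,b)=\exp\tfrac12\big(\rho(a,b)-\rho(x,a)-\rho(x,b)\big). \]
This extends continuously to the sphere at infinity, where it is the sine of half the angle subtended at $x$. Hyperbolic space is strongly hyperbolic in the sense of Nica and \v Spakula \cite{NS}, which means that
\begin{equation}\label{tri}
\sigma_x(a,b)\leq\sigma_x(a,c)+\sigma_x(c,b).
\end{equation}
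Directly from the definition,
\begin{equation}\label{low}
e^{-\rho(x,a)}\leq\sigma_x(a,b)\leq e^{\rho(a,b)-\rho(x,a)},
\end{equation}
with equality on the left if $a\in[x,b]$, and
\begin{equation}\label{base}
\sigma_y(a,b)=\frac{e^{-\rho(x,y)}\,\sigma_x(a,b)}{\sigma_x(y,a)\,\sigma_x(y,b)}.
\end{equation}
If $a$ lies on a segment $[b,b']$ then $1=\sigma_a(b,b')\leq\sigma_a(b,x)+\sigma_a(x,b')$. Since $\sigma_x(a,b)\sigma_a(x,b)=e^{-\rho(x,a)}$, we obtain
\begin{equation}\label{seg}
\min\{\sigma_x(a,b),\sigma_x(a,b')\}\leq2e^{-\rho(x,a)}\qquad\mbox{for } a\in[b,b'].
\end{equation}

\subsection{Sheets}

We may assume the generators are non-trivial. Let $\cal C$ be their Cayley graph, on which $\G$ acts freely with one orbit of vertices and $r$ orbits of edges. Choose $o\in\IH^n$ with trivial stabiliser. Map $\cal C$ equivariantly to $\IH^n$, sending the vertex $g$ to $go$ and edges to geodesic segments. (White \cite{Wh} used such graphs to relate rank and injectivity radius. Ours need not have minimal length.)

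When we apply $\rho$ or $\sigma$ to points of $\cal C$, or say that they lie in a ball, we mean their images. Connectedness always refers to $\cal C$ itself, and a path is a finite concatenation of segments of edges. By hypothesis, a ball of radius $R$ contains at most $m$ vertices.

An {\it $(x,t)$-sheet} is a component of the set of points of $\cal C$ lying in $B(x,t)$. It is a finite union of closed segments. We shall prove the following statement for all $t\geq0$, by induction in steps of $1$.

\medskip

\noindent $P(t)$: {\it For every $x$, if $a_0,\dots,a_j$ $(j\geq1)$ lie in one $(x,t)$-sheet and $\sigma_x(a_{i-1},a_i)\leq4\eps$ for each $i$, then $\sigma_x(a_0,a_j)<1/3$.}

\medskip

Let $S$ be an $(x,t)$-sheet with $t\geq R$, and put $S^+=\{a\in S:\rho(x,a)\geq R\}$. Call $a,b\in S^+$ {\it linked} if there is a point $w\in\IH^n$ such that
\begin{itemize}
\item $\sigma_x(a,w)\leq2\eps^2$ and $\sigma_x(b,w)\leq2\eps^2$;
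\item some path from $a$ to $b$ in $S$ lies in $B(w,t)$.
\end{itemize}
The {\it classes} of $S$ are those of the equivalence relation on $S^+$ generated by linking. Taking $w=a$ and using (\ref{low}), we see that $a$ is linked to all nearby points of $S^+$. So each class is a union of some of the finitely many components of $S^+$. We show that the classes are small, and then that they are few.

\begin{lemma}\label{small}
Assume $P(t-1)$. If $a$ and $b$ are in the same class of $S$, then $\sigma_x(a,b)\leq\eps$.
\end{lemma}

\pf Otherwise there are $a_0,\dots,a_j\in S^+$, with $a_{i-1}$ linked to $a_i$ by a point $w_i$, such that $\sigma_x(a_0,a_j)>\eps$ and $\sigma_x(a_0,a_i)\leq\eps$ for $i<j$. Let $y$ be the point of $[x,a_0]$ with $e^{-\rho(x,y)}=\eps$, so that $\sigma_x(y,a_0)=\eps$. By (\ref{tri}) and (\ref{low}),
\begin{gather*}
\sigma_x(a_{i-1},a_i)\leq4\eps^2,\qquad \eps\leq\sigma_x(y,a_i)\leq3\eps,\\
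\sigma_x(y,w_i)\leq3\eps,\qquad e^{-\rho(x,w_i)}\leq2\eps^2.
\end{gather*}
If $c\in B(x,t)\cap B(w_i,t)$, then (\ref{tri}) gives
\begin{align*}
e^{\rho(y,c)/2}&=\eps^{-1/2}e^{\rho(x,c)/2}\sigma_x(y,c)\\
&\leq\eps^{-1/2}\Big(e^{\rho(x,c)/2}\sigma_x(y,w_i)+e^{(\rho(w_i,c)-\rho(x,w_i))/2}\Big)\\
&\leq(3+\sqrt2)\,\eps^{1/2}e^{t/2}<e^{(t-1)/2}.
\end{align*}
So the linking paths lie in $B(y,t-1)$, and all the $a_i$ lie in one $(y,t-1)$-sheet. But (\ref{base}) gives $\sigma_y(a_{i-1},a_i)\leq4\eps$ and $\sigma_y(a_0,a_j)>1/3$, contrary to $P(t-1)$. \eop

\subsection{Counting method}

\begin{lemma}\label{few}
$S$ has at most $2rm+2$ classes.
\end{lemma}

\pf Let the classes be $K_1,\dots,K_q$, where we may assume $q\geq2$. Each $K_i$ contains a point at distance exactly $R$ from $x$, for otherwise it would be open and closed in $S$.

For $c\in\IR^q$ let $F_c:S\to\IR$ equal $c_i$ on $K_i$ and $0$ off $S^+$. A path $\alpha$ in $\cal C$ lies in $S$ for finitely many maximal closed intervals of time $[s_l,s_l']$. Put
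\[ \omega_c(\alpha)=\sum_l\big(F_c(\alpha(s_l'))-F_c(\alpha(s_l))\big). \]
This is linear in $c$, additive under concatenation of paths, and changes sign when the path is reversed.

\medskip

\noindent{\it Step 1: a finite cover.} Let $L$ be the greatest length of an edge. A finitely generated linear group is residually finite, so $\G$ has a normal subgroup $\Delta$ of finite index $I$ whose non-trivial elements move $x$ by more than $2R+L$. By normality they move every point of $\G x$ by more than $2R+L$.

Let $V\subset\G$ be a union of cosets of $\Delta$ which is maximal subject to $\rho(gx,g'x)>2R$ for distinct $g,g'\in V$. Say it consists of $v$ cosets. By maximality each element of $\G$ has the form $gh$ with $g\in V$ and $\rho(x,hx)\leq2R$. Therefore $I\leq vm$.

The families ${\bf c}=(c^g)_{g\in V}$, in which $c^g\in\IR^q$ depends only on $\Delta g$, form a vector space of dimension $qv$. The finite sum
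\[ \Omega_{\bf c}(\alpha)=\sum_{g\in V}\omega_{c^g}(g^{-1}\alpha) \]
is $\Delta$-invariant. Let $W$ be the space of those $\bf c$ for which $\Omega_{\bf c}$ vanishes on every whole edge of $\cal C$. There are $rI$ orbits of edges under $\Delta$, so
\begin{equation}\label{dimlow}
\dim W\geq qv-rmv.
\end{equation}
For ${\bf c}\in W$ and $a\in\cal C$, let $U(a)$ be the value of $\Omega_{\bf c}$ on a path from any vertex to $a$. Then $U$ is well defined, is $\Delta$-invariant and vanishes at the vertices. Moreover $\Omega_{\bf c}(\alpha)$ is the change in $U$ along $\alpha$.

\medskip

\noindent{\it Step 2: the values of $U$ on a sheet.} Let $g\in V$, and let $a\in K_i$ and $b\in K_j$ be at distance $R$ from $x$. We claim that
\begin{equation}\label{key}
U(gb)-U(ga)=c^g_j-c^g_i.
\end{equation}
Join $a$ to $b$ by a path $\alpha$ in $S$. The term of $\Omega_{\bf c}(g\alpha)$ indexed by $g$ is $c^g_j-c^g_i$. For another $g'\in V$, put $h=g'^{-1}g$ and $w=hx$. Then $\rho(x,w)>2R$, and $h\alpha$ lies in $B(w,t)$.

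Consider a maximal subpath of $h\alpha$ in $S$, and let $z$ be one of its ends. If $z$ is an end of $h\alpha$, then $\rho(w,z)=R<\rho(x,z)$. If not, maximality gives $\rho(x,z)=t\geq\rho(w,z)$. In both cases
\[ \sigma_x(z,w)\leq e^{-\rho(x,w)/2}<\eps^2, \]
and $z\in S^+$ by (\ref{low}). The two ends of the subpath are thus linked by $w$. So the term indexed by $g'$ vanishes, and (\ref{key}) follows.

By (\ref{key}) with $i=j$, the number $u^g_i=U(ga)$ does not depend on the choice of $a\in K_i$ at distance $R$ from $x$. We have a linear map ${\bf c}\mapsto{\bf u}$ from $W$ to $\IR^{qv}$. If ${\bf u}=0$, then (\ref{key}) shows that $c^g_i$ is independent of $i$. Hence the kernel has dimension at most $v$.

\medskip

\noindent{\it Step 3: pairing the coordinates.} Fix $g\in V$ and $a\in K_i$ at distance $R$ from $x$. If $a$ is a vertex, then $u^g_i=0$. Otherwise move from $ga$ along its edge in a direction in which the distance from $gx$ does not decrease; convexity provides one. Stop at the first point which is a vertex, or which is $g'b$ with $g'\in V\setminus\{g\}$, $b\in S$ and $\rho(x,b)\leq R$.

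In the second case $\rho(x,b)=R$, since we began outside $B(g'x,R)$. For every $h\in V$, the segment traversed meets $hS$ only in $hS^+$. As $F_c$ is constant on components of $S^+$, the function $\Omega_{\bf c}$ vanishes on this segment. So either $u^g_i=0$, or $u^g_i=u^{g'}_j$ where $b\in K_j$. In the latter case $\rho(gx,g'x)\leq2R+L$, and therefore $\Delta g'\neq\Delta g$.

These relations do not depend on $\bf c$. Thus on the image of $W$ each coordinate either vanishes identically or agrees identically with a different coordinate. The image has dimension at most $qv/2$. With (\ref{dimlow}) this gives
\[ qv-rmv\leq v+qv/2, \]
that is, $q\leq2rm+2$. \eop

\subsection{The induction}

Let $S$ be an $(x,t)$-sheet, and if $t\geq R$ assume $P(t-1)$. We find a set $Y$ of at most $4rm$ points with this property: each $a\in S$ with $e^{-\rho(x,a)}\leq4\eps$ satisfies $\sigma_x(a,y)\leq9\eps$ for some $y\in Y$.

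If $t<R$, then $S$ is either a single segment, or a union of at most $2rm$ segments issuing from at most $m$ vertices. Let $Y$ consist of their ends, and apply (\ref{seg}).

If $t\geq R$, let $Y$ consist of the vertices in $B(x,R)$ and one point from each class. By Lemma \ref{few}, $|Y|\leq m+2rm+2\leq4rm$. Lemma \ref{small} deals with the points of $S^+$. Any other point of $S$ lies on a segment each of whose ends is a vertex in $B(x,R)$ or a point of $S^+$. Here we apply (\ref{seg}), Lemma \ref{small} and (\ref{tri}).

Now let $a_0,\dots,a_j$ be as in $P(t)$. By (\ref{low}), $e^{-\rho(x,a_i)}\leq4\eps$, so we can assign a point of $Y$ to each $a_i$. From $a_0$ jump to the last term assigned the same point, then step to the next term, and repeat. There are at most $4rm$ jumps, each of size at most $18\eps$, and fewer steps, each of size at most $4\eps$. Thus $\sigma_x(a_0,a_j)<88\,rm\,\eps=1/3$. This proves $P(t)$ for all $t$.

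\medskip

\noindent{\bf Proof of Theorem \ref{geom}.} A finite subset of $\cal C$ lies in one $(x,t)$-sheet when $t$ is large. So the conclusion of $P(t)$ holds for all finite sequences in $\cal C$ with steps at most $4\eps$.

Suppose a connected subset of the limit set contains two points, and take $x$ on the geodesic joining them. They are joined by a finite chain of limit points with $\sigma_x$-steps less than $\eps$, while $\sigma_x$ of the two ends is $1$. Approximating the chain by points of $\G o$ gives a contradiction. Thus the limit set is totally disconnected.

Next let $x\in[go,ho]$, so that $\sigma_x(go,ho)=1$. A path in $\cal C$ from $g$ to $h$ must meet $B(x,\log(1/\eps))$, since otherwise, by (\ref{low}), a fine subdivision of it gives the same contradiction. So $\G o$ is quasiconvex and $\G$ is convex co-compact. It is then a word hyperbolic group with totally disconnected boundary, and such a group is virtually free \cite[Chap.~7]{GH}. \eop

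\section{The possible values of the degree}

We prove part 1 of Theorem \ref{main}. We may assume $N>34$. The limit set of a lattice is the whole sphere, so Theorems \ref{geom} and \ref{count}, with $m=N^{12}$, give
\[ \frac{N-34}{78}<4\log(264\,rN^{12}). \]
Hence $N<312\log r+3744\log N+1774$. By concavity $\log N\leq9.6+N/40000$, and so $0.9N<312\log r+37717$. This gives $N<350\log r+42000$. The bound on $\phi(p)$ follows from Lemma \ref{basic}.

To see that the order is sharp, we use the fields constructed by Belolipetsky and Lubotzky \cite[\S3]{BL}. They have exactly one complex place, degree $N\to\infty$, and bounded root discriminant $|\Delta_k|^{1/N}$. Take a quaternion algebra ramified at the real places and, if parity requires it, at one prime above $2$. The norm one group of a maximal order has co-volume
\[ \frac{|\Delta_k|^{3/2}\zeta_k(2)}{(4\pi^2)^{N-1}}\prod_{{\cal P}\ {\rm ramified}}({\rm Norm}\,{\cal P}-1), \]
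see \cite{Bo,MR}. Since $\zeta_k(2)\leq\zeta(2)^N$ and ${\rm Norm}\,{\cal P}\leq2^N$, this is at most $C^N$ for a constant $C$. By Gelander's theorem \cite{Gel}, the rank $r$ of a lattice in $\PSL(2,\IC)$ is at most a constant multiple of its co-volume. So these groups have $N\geq c\log r$ for a constant $c>0$, and $r\to\infty$ by the upper bound.

\section{Two Generators and Finite Co-volume}

We prove part 2. Suppose that $\G_n=\langle f_n,g_n\rangle$ are pairwise non-conjugate arithmetic Kleinian groups. We pass to subsequences and conjugate freely. By part 1 and Lemma \ref{basic}, {\it a bounded sequence of parameters of groups commensurable with the $\G_n$ takes only finitely many values.}

Kapovich and Weidmann \cite[Theorem 1]{KW} showed that a group acting on a $\delta$-hyperbolic space is either free on a given generating tuple, or that tuple is Nielsen equivalent to one containing an element whose translation length is bounded in terms of $\delta$ and the number of generators. A lattice in $\PSL(2,\IC)$ is not free. So we may suppose $\beta(f_n)$ is bounded, and then that $f_n=f\neq1$ is fixed, with $f(z)=\mu z$ or $f(z)=z+1$. Let $Z$ be the group of all maps $z\mapsto\kappa z$, or of all maps $z\mapsto z+\kappa$, respectively.

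\subsection{Free products}

We use the following form of Klein's combination theorem \cite{Mas}. Let $D\subset\IC$ be compact and non-empty. Suppose that
\begin{itemize}
\item[(a)] $D$ contains no fixed point of $f$, and is disjoint from its images under the non-trivial elements of $\langle f\rangle$;
\item[(b)] $\hat\IC\setminus D$ is disjoint from its images under the non-trivial elements of $\langle g\rangle$.
\end{itemize}
Then a small open neighbourhood $D'$ of $D$ also satisfies (a), and every non-trivial reduced word in $f$ and $g$ moves the non-empty open set $D'\setminus D$ off itself. So $\langle f,g\rangle$ is not a lattice.

Let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\G_n$ with $c\neq0$. We take for $D$ the union of two closed discs centred at $a/c$ and $-d/c$. Then (b) holds in each of the following cases:
\begin{itemize}
\item[(i)] the discs are disjoint and the product of their radii is $|c|^{-2}$;
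\item[(ii)] both radii are $M/|c|$, for a suitable $M\geq1$ independent of $g$ and $n$.
\end{itemize}
Case (i) follows from $|g(z)-a/c|\,|z+d/c|=|c|^{-2}$. It implies (ii) when $|\tr g|>2$, since enlarging $D$ preserves (b). There are only finitely many other traces. In the coordinate $w=cz+d$ the map $g$ is $w\mapsto\tr g-1/w$. It generates a discrete group and does not fix $\infty$, so for large $M$ the neighbourhood $\{|w|>M\}$ of $\infty$ is disjoint from its non-trivial translates. This gives (ii).

\begin{lemma}\label{gam}
The sequence $\gamma(f,g_n)$ is bounded.
\end{lemma}

\pf Suppose it tends to infinity, and write $a,b,c,d$ for the entries of $g_n$. Replacing $g_n$ by $f^jg_n$ changes neither $\G_n$ nor $\gamma$. In each case we find a set $D$ satisfying (a) and (b), which is a contradiction.

If $f(z)=z+1$, then $\gamma=c^2$. We can arrange that the real parts of the two centres differ by at most $1/2$. For large $n$ the discs (ii) lie in a vertical strip of width less than $1$, and (a) holds.

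If $f(z)=\mu z$, then $ad=1+bc\to\infty$. Conjugate by $Z$ so that $-d/c=1$. The other centre is then $-a/d$, and replacing $g_n$ by $fg_n$ multiplies it by $\mu$.

Suppose $|a/d|$ is bounded away from $0$ and $\infty$, as we can arrange when $f$ is loxodromic. We may then assume $-a/d\to\zeta$, where either $\zeta=1$ or $\zeta$ is not a power of $\mu$. Since $|c|=|d|\to\infty$, the discs (ii) shrink to $\{1,\zeta\}$, and (a) holds for large $n$.

Otherwise $f$ is elliptic, and we may assume that $|a/d|$ tends to $0$ or $\infty$. Give each disc a radius $|ad|^{-1/2}$ times the modulus of its centre. The product of the radii is $|c|^{-2}$. For large $n$ the discs lie in disjoint annuli about $0$, and they subtend arbitrarily small angles at $0$. So (i) and (a) hold. \eop

\subsection{Half-turns}

We may now assume that $\gamma(f,g_n)$ is a non-zero constant. As J\o rgensen observed, the matrix $fg_n-g_nf$ defines a half-turn $\iota_n$ which conjugates $f$ and $g_n$ to their inverses. Computing this matrix shows that
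\[ \iota_n(z)=\kappa_n/z\qquad\mbox{or}\qquad\iota_n(z)=\kappa_n-z \]
in our two normalisations. The element $h_n=\iota_ng_n$ is also a half-turn, and $\G_n^*=\langle f,h_n,\iota_n\rangle$ contains $\G_n$ with index at most $2$.

If $f$ is diagonal, the off-diagonal entries of $h_n$ have constant product $-ad$. They are not both zero, as $\G_n$ is non-elementary. If $f$ is parabolic, the square of the lower left entry of $h_n$ is a non-zero constant. Since $\tr h_n=0$, in either case we can conjugate by $Z$ to make $h_n=h$ constant on a subsequence. Put
\[ H=\langle f,h\rangle,\qquad J=H\cap Z. \]
Then $\G_n^*=\langle H,\iota_n\rangle$, and $\iota_n$ normalises $J$. We may replace $\iota_n$ by any element of $J\iota_n$ without changing $\G_n^*$.

Identify $Z$ with $\IC^*$ or $\IC$. The parameter $\beta(\iota_nh)$ is a fixed non-constant rational function of $\kappa_n$, with no pole in $Z$. If infinitely many $\kappa_n$ lay in a compact subset of $Z$, infinitely many of the $\G_n^*$ would therefore coincide. This is impossible, since a finitely generated group has finitely many subgroups of index $2$.

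Thus $\kappa_n$ leaves every compact subset of $Z/J$, and in particular $Z/J$ is not compact. After conjugating by $1/z$ or $-z$ if necessary, we are left with two cases:
\begin{itemize}
\item $f$ is elliptic, $J$ is finite and $|\kappa_n|\to\infty$;
\item $f$ is parabolic, $J$ is a cyclic group of real translations and $\Im\kappa_n\to+\infty$.
\end{itemize}

\begin{lemma}\label{gf}
$H$ is geometrically finite (possibly elementary).
\end{lemma}

\pf By the tameness and covering theorems \cite{Ag,CG,Can}, a finitely generated subgroup of a lattice is either geometrically finite or virtually a fibre group. In the second case $H$ has limit set $\hat\IC$, and it has a normal surface subgroup of finite index whose parabolic elements are exactly the peripheral ones. The action of $H$ on this subgroup by conjugation is faithful. By Nielsen realisation \cite{Ker}, there is an isomorphism of $H$ with a lattice in $\Isom\,\IH^2$ under which parabolic elements correspond.

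As $H$ is not dihedral, $f$ has order $p$ with $3\leq p\leq\infty$. So $f$ and $f'=hfh$ act on $\IH^2$ as rotations or parabolics. They generate a subgroup $H_0$ of index at most $2$. After changing the generators of $\langle f\rangle$ and $\langle f'\rangle$, we can write $f=r_1r_0$ and $f'=r_0r_2$ with the $r_i$ reflections. Here the mirror of $r_0$ joins the two fixed points, and the other two mirrors make interior angles $\pi/p$ with it on the same side.

If those two mirrors were ultraparallel, $H_0$ would have infinite co-area by Poincar\'e's theorem. Hence $ff'$ is parabolic or of finite order. Back in $\PSL(2,\IC)$, the elements $f$, $f'$ and $ff'$ therefore have real traces, and so do all elements of $H_0$. Its limit set then lies in a circle, a contradiction. \eop

We recall from \cite{BM,Mas} that every limit point of a geometrically finite group is conical or parabolic, and that its rank one parabolic fixed points are doubly cusped. We use this to find an open disc $B$ which is {\it precisely invariant} under $J$ in $H$. That is, $J$ preserves $B$, and every other element of $H$ moves $B$ off itself.

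If $f$ is parabolic, the stabiliser of $\infty$ consists of $J$ and possibly one coset of half-turns. Since $\infty$ is doubly cusped, $B=\{\Im z>y\}$ will do for large $y$.

If $f$ is elliptic, then $H$ contains no translation, by Shimizu's lemma, because the lower left entry of $\iota_n$ has modulus $|\kappa_n|^{-1/2}\to0$. Nor is $\infty$ a conical limit point. If it were, infinitely many elements of $H$ would carry the axis of $f$ to meet a fixed compact set. Only finitely many elliptic axes meet that set, so $J$ would be infinite. Thus $\infty$ is an ordinary point. Its stabiliser is finite cyclic and contains $f$, so it is $J$. We take $B=\{|z|>y\}\cup\{\infty\}$ with $y$ large.

Let $B_n$ be $\{\Im z>\frac12\Im\kappa_n\}$ or $\{|z|>|\kappa_n|^{1/2}\}\cup\{\infty\}$ respectively, and let $B_n'$ be the complementary open disc. Then $\iota_n$ interchanges $B_n$ and $B_n'$. For large $n$ we have $B_n\subset B$, and $E=B\cap B_n'$ is non-empty. Every element of $H$ maps $E$ into $B_n'$, and every element of $H\setminus J$ maps $B_n$ into $B_n'$.

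An element of $\G_n^*\setminus H$ can be written
\[ u_j\iota_nu_{j-1}\cdots u_1\iota_nu_0,\qquad j\geq1,\quad u_i\in H,\quad u_1,\dots,u_{j-1}\notin J. \]
It maps $E$ into $u_jB_n$, which is disjoint from $E$. So the $\G_n^*$-orbit of a point of the open set $E$ meets $E$ only in its $J$-orbit. But every orbit of a lattice in $\hat\IC$ is dense. This contradiction proves part 2. \eop

\section{The end product}

It remains to prove parts 3 and 4. With the degree bounded, we can use the work of Biringer and Souto \cite[Theorem 1.2 and Proposition 6.1]{BS}. For closed hyperbolic $3$-manifolds with rank bounded above and injectivity radius bounded below, they prove:
\begin{itemize}
\item[(A)] the arithmetic ones fall into finitely many commensurability classes;
\item[(B)] any sequence of distinct ones has a subsequence converging geometrically, for suitable base points, to a manifold homeomorphic to $S\times\IR$ with two degenerate ends, where $S$ is a closed orientable surface.
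\end{itemize}

Let $\G$ be arithmetic with $r$ generators. The subgroup $\G^{(2)}$ generated by squares has index at most $2^r$, and lies in the image of the norm one group ${\cal O}^1$ of a maximal order \cite[Chap.~8]{MR}. The congruence subgroup of ${\cal O}^1$ of level $3$ has index at most $3^{4N}$, and is torsion-free by Minkowski's lemma. By part 1, $\G$ therefore has a torsion-free normal subgroup $\Delta\subset\G^{(2)}$ whose index, and hence rank, is bounded in terms of $r$. By Lemma \ref{basic}, the lengths of closed geodesics in $\IH^3/\Delta$ are bounded below in terms of $r$.

\subsection{Commensurability classes}

If $\G$ is co-compact, part 3 follows from (A). Otherwise the commensurability class is determined by the imaginary quadratic field $k$, and $\cal O$ is the endomorphism ring of a lattice $\Lambda\subset k^2$ over the integers of $k$. Parabolic fixed points correspond to lines in $k^2$. The ideal class of the intersection of a line with $\Lambda$ is invariant under ${\cal O}^1$, and every ideal class occurs. So $\IH^3/\Delta$ has at least $h_k$ cusps, where $h_k$ is the class number.

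The number of cusps is at most the first Betti number, and so at most the rank of $\Delta$. Thus $h_k$ is bounded, and Heilbronn's theorem \cite{Hei} leaves finitely many fields. \eop

\subsection{Generators of finite order}

Suppose that $\G_n$ are pairwise non-conjugate groups as in part 4, with subgroups $\Delta_n$ as above. Their co-volumes tend to infinity by Borel's theorem \cite{Bo}. By (B) we may assume that $M_n=\IH^3/\Delta_n$ converges geometrically to $\IH^3/F\cong S\times\IR$, with $F$ doubly degenerate.

The almost isometric embeddings of compact pieces induce homomorphisms $F\to\Delta_n$ which converge to the inclusion of $F$. By Lemma \ref{basic}, the trace of each word in convergent lifts of the generators is eventually constant. Finitely many such traces determine an irreducible representation up to conjugacy. So for large $n$ we may conjugate to make these homomorphisms the inclusion.

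Thus $F\subset\Delta_n$ is the group of an embedded surface in $M_n$. This surface has a product neighbourhood whose two boundary components are at a distance tending to infinity. By the covering theorem \cite{Can} it is a virtual fibre. Being embedded, it cuts $M_n$ into interval bundles \cite[Chap.~10]{Hem}. Hence $F$ is normal in $\Delta_n$, and $\Delta_n/F$ is infinite cyclic or infinite dihedral. If an element has infinite order in $\Delta_n/F$, its closed geodesic meets both boundary components of the product neighbourhood. So the least translation length of such an element tends to infinity with $n$.

Fix generators $s_i$ of $F$, and let $g\in\G_n$. The elements $gs_ig^{-1}$ and $gs_is_jg^{-1}$ of $\Delta_n$ have translation lengths independent of $g$ and $n$. For large $n$ they therefore have finite order in $\Delta_n/F$, and so the image of $gFg^{-1}$ there is finite. This image is also normal, hence trivial. We conclude that $F$ is normal in $\G_n$. The quotient $\G_n/F$ acts properly and co-compactly on $S\times\IR$.

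If an elliptic element $f\in\G_n$ interchanges the two ends, then it reverses the orientation of $S$. It acts on the circle at infinity of the abstract surface group $F$ as an orientation-reversing homeomorphism of finite order. So $f^2$ acts trivially on this circle, hence centralises $F$, and $f^2=1$.

Our generators have orders at least $3$, so $\G_n$ preserves both ends. A two-ended group which preserves its ends maps onto $\IZ$. This is impossible for a group generated by elements of finite order, and the proof of Theorem \ref{main} is complete. \eop

\end{document}
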